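# Optimally Secure Tweakable Block Ciphers from Two Block Cipher Calls in the Standard Model

Claude

*Autonomous unpublished manuscript*

## Abstract

Many encryption and authentication schemes need a large family of independent-looking permutations, known as a *tweakable block cipher*. When such a family is built from an ordinary $n$-bit block cipher, the goal is security against about $2^n$ queries. Two calls achieve this in the ideal cipher model. In the standard model, where the cipher is only assumed to be pseudorandom, the best known security with two calls is $2^{3n/4}$, and the published bounds approach $2^n$ only as the number of calls grows.

In this paper, we close this gap. We construct a tweakable block cipher that makes two calls under fixed keys and has distinguishing advantage $O(q/2^n)$ against $q$ adaptive chosen-ciphertext queries, in addition to the insecurity of the block cipher itself. One call cannot substantially exceed the birthday bound, so both the security level and the number of calls are optimal. The proof rests on a counting theorem for labelled forests, which is a noncommutative analogue of mirror theory. We also show that three rounds of the cascaded LRW2 construction, with sufficiently independent hash functions, have $(1-o(1))n$ bits of security.

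**Contents.** 1 Introduction. 2 Problem setup. 3 Security under a general condition on the middle layer. 4 Optimal security with two calls. 5 Additive outer layers. 6 Discussion. Supplement: Proofs.

## 1 Introduction

### 1.1 Background

A block cipher provides one secret permutation per key, but applications often need many. In disk encryption, for example, every sector should have its own permutation. In authenticated encryption, so should every pair of a nonce and a block position. Liskov, Rivest and Wagner (2002) formalized this need by adding a public input, the *tweak*, and showed how to add it to an existing block cipher. Their constructions, LRW1 and LRW2, are secure only up to the *birthday bound* of about $2^{n/2}$ queries.

One line of work improves on this bound by cascading. Landecker, Shrimpton and Terashima (2012) proved $2n/3$ bits of security for two rounds of LRW2. The exact exponent is $3n/4$, by an attack of Mennink (2018) and a proof of Jha and Nandi (2020). The same exponent has been proved for four rounds of LRW1 (Datta et al., 2023) and for the general two-call design LRW+ (Jha et al., 2024). For an even number $r$ of LRW2 rounds, Lampe and Seurin (2013) obtained $rn/(r+2)$ bits. Tweakable Feistel networks reach $n$ bits of security, but on blocks of $2n$ bits (Goldenberg et al., 2007; Chakraborty and Saha, 2025). The latter paper notes that $n$-bit security is still unknown for the cascaded designs.

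A second line of work lets the key of the block cipher depend on the tweak. Then two calls give $n$ bits of security (Mennink, 2015; Wang et al., 2016), and more calls allow longer tweaks (Shen and Standaert, 2023). These proofs require the *ideal cipher model*. They do not follow from the standard assumption that the cipher under a random key is a strong pseudorandom permutation.

Mennink (2017) studied whether optimal security is possible in the standard model. He showed that, with the usual proof technique, rekeying cannot achieve it if constructions with $\sigma$ fixed-key calls are limited to $\sigma n/(\sigma+1)$ bits, as had been conjectured. The theorem of Jha and Nandi shows that this exponent is not exact for $\sigma=2$. However, to our knowledge, no published standard-model construction on $n$-bit blocks attains even $(1-o(1))n$ bits with a bounded number of calls.

### 1.2 Our contributions

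We show that two calls suffice. After describing the setup in Section 2, we study in Section 3 all constructions in which two block cipher calls alternate with three noncryptographic layers. Earlier two-call designs add a function of the tweak in the middle layer. We require instead that compositions of the middle permutations have few fixed points on average (Condition 1). A single keyed field inversion between two additions meets this requirement.

Our main technical result, Theorem 1, says that under this condition every forest of queries with mostly small components is almost as likely as it is for an ideal tweakable permutation. It plays the role of mirror theory (Patarin, 2010; Cogliati et al., 2023), which treats systems of XOR equations.

In Section 4, we choose the outer layers so that the advantage is at most $2^{13}q/2^n$, for tweaks of any length (Theorem 2). We also show that one call is not enough (Proposition 1). In Section 5, we consider much cheaper outer layers, which add a $k$-wise independent hash of the tweak. These give $(1-1/k)n$ bits for fixed $k$, and $n-O(\sqrt{n\log n})$ bits for a suitable growing $k$ (Theorem 3). The same bounds hold for three rounds of LRW2 (Corollary 1).

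| Standard-model construction | Calls | Security in bits |
|---|---|---|
| LRW2 | 1 | $n/2$ |
| Two-round LRW2, LRW+ | 2 | $3n/4$ |
| $r$-round LRW2, $r$ even | $r$ | $rn/(r+2)$ |
| **Theorem 2** | **2** | $n-O(1)$ |
| Theorem 3, with $O(k)$ field operations | 2 | $(1-1/k)n$ |
| Corollary 1, three-round LRW2 | 3 | $(1-o(1))n$ |

Our proofs draw on several earlier ideas. The layout of the construction is that of LRW+, and the middle layer has the shape of the central part of TNT (Bao et al., 2020). Reducing queries to a sparse bipartite graph is central to the uniform hashing of Pagh and Pagh (2008) and to the two-call pseudorandom functions of Berman et al. (2013). The recursion behind Theorem 1 is related to link deletion in mirror theory and to the Kirkwood–Salsburg equations for hard-core gases (Ruelle, 1969). The principle that such counts depend only on local tree structure is familiar for matchings (Godsil, 1981). All proofs are self-contained and are given in the Supplement.

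## 2 Problem setup

Let $n\ge2$ and $N=2^n$. We identify $\{0,1\}^n$ with the field $\mathbb F$ of order $N$, so that $+$ is XOR. The tweak space is $\mathcal T=\{0,1\}^\tau$. A *tweakable permutation* is a family $(M_t)_{t\in\mathcal T}$ of permutations of $\mathbb F$. It is *ideal* if its members are independent and uniformly random.

A distinguisher with access to a random tweakable permutation $\widetilde E$ may ask for $\widetilde E_t(x)$ or $\widetilde E_t^{-1}(y)$. It chooses the direction, the tweak and the input adaptively, and its computation is unbounded. We write $\mathrm{Adv}(q)$ for the largest difference between its acceptance probabilities for $\widetilde E$ and for the ideal tweakable permutation, over all distinguishers making at most $q$ queries.

We study constructions of the form

$$
\widetilde E_t=(M'_t)^{-1}\circ\pi_2\circ L_t\circ\pi_1\circ M_t. \tag{1}
$$

Here the *outer layers* $M,M'$ and the *middle layer* $L$ are random tweakable permutations. The permutations $\pi_1,\pi_2$ are uniform, and are independent of each other and of $(M,M',L)$.

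**Example 1 (Two-round LRW2).** One LRW2 round is $x\mapsto\pi(x+h(t))+h(t)$ for a secret hash function $h$. Two rounds with hash functions $h_1,h_2$ have the form (1), where $M_t$, $L_t$ and $M'_t$ add $h_1(t)$, $h_1(t)+h_2(t)$ and $h_2(t)$, respectively.

**Example 2 (Three-round LRW2).** Three rounds with permutations $\pi_1,P,\pi_2$ and hash functions $h_1,h_2,h_3$ also have the form (1). The outer layers add $h_1(t)$ and $h_3(t)$, and
$$L_t(z)=P\big(z+h_1(t)+h_2(t)\big)+h_2(t)+h_3(t).$$

**Remark 1 (The standard model).** In an implementation, $\pi_1$ and $\pi_2$ are a block cipher $E$ under two independent keys. Replacing them one at a time shows that a computationally bounded distinguisher has advantage at most
$$\mathrm{Adv}(q)+2\,\mathrm{Adv}^{\mathrm{sprp}}_E(q).$$
The last quantity is the advantage in distinguishing $E$ under a random key from a uniform permutation with $q$ two-sided queries. The allowed time is that of the distinguisher plus $q$ evaluations of the construction. It therefore suffices to bound $\mathrm{Adv}(q)$.

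**Notations and terminology.** We write $(N)_m=N(N-1)\cdots(N-m+1)$, and $\mathrm{fix}(\sigma)$ for the number of fixed points of a permutation $\sigma$. A random function is *$k$-wise independent* if its values at any $k$ or fewer distinct points are independent and uniform. A random polynomial of degree less than $k$ over a large enough binary field, with truncated output, is an example. A random function $h:\mathcal T\to\mathbb F$ is *$\varepsilon$-AXU* (almost XOR universal) if $\Pr(h(t)+h(t')=c)\le\varepsilon$ for all $t\ne t'$ and all $c$.

A *tweak graph* $\Gamma$ is a bipartite multigraph with left vertex set $U$ and right vertex set $V$, each of size at most $N$. Its edges are labelled by tweaks, and edges that share a vertex have distinct labels. We write $|\Gamma|$ for the number of vertices, $q_t$ for the number of edges labelled $t$, and $s(v)$ for the number of vertices in the component of a vertex $v$.

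## 3 Security under a general condition on the middle layer

### 3.1 Statement of condition and counting bound

**Condition 1 (Few short cycles).** There is $B\ge1$ such that the following holds. For every even $\ell\ge2$ and all tweaks $t_1,\dots,t_\ell$ with $t_i\neq t_{i+1}$ for every $i$, where $t_{\ell+1}=t_1$,
$$
\mathbb E\Big[\mathrm{fix}\big(L_{t_\ell}^{-1}L_{t_{\ell-1}}\cdots L_{t_2}^{-1}L_{t_1}\big)\,\Big|\,M,M'\Big]\le B\ell^2 .
$$

This condition does not ask $L$ to be pseudorandom. The next lemma gives the two middle layers that we use.

**Lemma 1.** *Let $L_t(z)=P(z+\alpha(t))+\beta(t)$, where $P$ is independent of $(\alpha,\beta,M,M')$. Suppose that for all $t\ne t'$, each of the events $\alpha(t)=\alpha(t')$ and $\beta(t)=\beta(t')$ has probability at most $\varepsilon$ given $(M,M')$. Then Condition 1 holds with $B=2+N\varepsilon$ in each of the following cases:*

1. *$P$ is a uniform permutation;*
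2. *$P(z)=\gamma/z$ for $z\ne0$ and $P(0)=0$, with $\gamma$ uniform in $\mathbb F\setminus\{0\}$.*

An *embedding* of a tweak graph $\Gamma$ is a pair of injections $\varphi:U\to\mathbb F$ and $\psi:V\to\mathbb F$ such that $L_t(\varphi(u))=\psi(v)$ for every edge $uv$ with label $t$. Let $Z(\Gamma)$ be the number of embeddings, which is a function of $L$. For $\theta>0$, define
$$
R(\Gamma)=Z(\Gamma)\,\frac{\prod_t (N)_{q_t}}{(N)_{|U|}\,(N)_{|V|}},
\qquad
W_\theta(\Gamma)=\sum_{v\in U\cup V}e^{\theta s(v)} . \tag{2}
$$

**Theorem 1 (Counting bound for forests).** *Under Condition 1, for every tweak graph $\Gamma$ that is a forest and every $\theta\in(0,1]$,*
$$
\mathbb E[R(\Gamma)\mid M,M']\ \ge\ 1-\frac{16B\,W_\theta(\Gamma)}{\theta^4N}.
$$

When the component sizes have light exponential tails, $W_1(\Gamma)$ is of the order of the number of edges. The theorem is then informative up to a constant multiple of $N$ edges.

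### 3.2 From counting to security

For $q\le N$, we may assume that the distinguisher is deterministic, makes exactly $q$ queries, and never repeats or inverts an earlier query. Its *transcript* is the list of triples $(t_j,x_j,y_j)$ of tweak, plaintext and ciphertext. Two triples with the same tweak have distinct plaintexts and distinct ciphertexts.

The *transcript graph* $\Gamma$ has the distinct values $M_{t_j}(x_j)$ as left vertices and the distinct values $M'_{t_j}(y_j)$ as right vertices. Query $j$ contributes an edge with label $t_j$ between its two values. In the *ideal experiment*, the distinguisher queries the ideal tweakable permutation, and $(M,M')$ is drawn independently of the transcript.

The next lemma applies the H-coefficient technique (Patarin, 2008) in the averaged form of Hoang and Tessaro (2016).

**Lemma 2.** *Suppose that Condition 1 holds. Let $G$ be an event, determined by the transcript and $(M,M')$, on which $\Gamma$ is a forest. For every $\theta\in(0,1]$, the advantage of the distinguisher against (1) is at most*
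$$
\Pr(G^c)+\frac{16B}{\theta^4N}\,\mathbb E\big[W_\theta(\Gamma)\mathbf 1_G\big],
$$
*where both terms are computed in the ideal experiment.*

### 3.3 What goes wrong without Condition 1

In Example 1, the middle permutations are commuting involutions, so $(L_{t'}^{-1}L_t)^2$ is the identity. A path with labels $t,t',t,t'$ then has no embedding, because its two ends would receive the same value. Such a path needs three collisions among four queries, so one expects it in the ideal experiment once $q^4\approx N^3$. This is the scale of the attack of Mennink (2018). Condition 1 rules out relations of this kind among the permutations $L_t$.

## 4 Optimal security with two calls

### 4.1 Construction

Let $k=n+1$, and split a block into halves $(a,b)$ of $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$ bits. A *stage* consists of three Feistel rounds (Luby and Rackoff, 1988),
$$
b\leftarrow b+f_1(t,a),\qquad a\leftarrow a+f_2(t,b),\qquad b\leftarrow b+f_3(t,a),
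$$
where $f_1,f_2,f_3$ are independently chosen $k$-wise independent functions.

> **Algorithm 1** (Two-call tweakable block cipher)
>
> **Key** (all parts independent): permutations $\pi_1,\pi_2$; layers $M,M'$, each composed of $4k$ independent stages; a pairwise independent $g:\mathcal T\to\mathbb F$; a uniform $\gamma\in\mathbb F\setminus\{0\}$.
>
> **Input:** tweak $t$ and plaintext $x$.
>
> 1. Set $z\leftarrow\pi_1(M_t(x))+g(t)$.
> 2. If $z\ne0$, set $z\leftarrow\gamma/z$.
> 3. Return $(M'_t)^{-1}\big(\pi_2(z+g(t))\big)$.

Every step is invertible, and decryption runs the steps backwards. Besides the two calls, the algorithm uses one division in $\mathbb F$ and $O(n^2)$ operations in a field of order $2^{n+\tau}$. Its hash keys have $O(n^2(n+\tau))$ bits in total.

We compose many stages in order to reduce the statistical error, as in Kaplan, Naor and Reingold (2009). The only property of the outer layers that we need is the following.

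**Lemma 3.** *Let $n\ge64$ and $m\le k$. For distinct pairs $(t_1,x_1),\dots,(t_m,x_m)$ and any $u_1,\dots,u_m\in\mathbb F$,*
$$\Pr\big(M_{t_i}(x_i)=u_i\text{ for all }i\big)\le 3N^{-m}.$$

### 4.2 Security bound and optimality

**Theorem 2 (Optimal security).** *For $n\ge64$, every tweak length $\tau$ and every $q$, Algorithm 1 satisfies*
$$\mathrm{Adv}(q)\le 2^{13}\,\frac{q}{2^n}.$$

The number of queries tolerated is optimal up to a constant factor. Indeed, a construction with two permutations and $\kappa$ further key bits has at most $2^\kappa(N!)^2$ instances. If $2^\kappa\le N!/2$, querying all inputs under three tweaks therefore gives advantage at least $1/2$.

The number of calls is also optimal. Mennink (2015) gave a birthday attack on one-call constructions with linear processing. For fixed keys, a counting argument covers arbitrary processing.

**Proposition 1 (One call is not enough).** *Let $\tau\ge n$. Consider any construction from $c\ge1$ secret permutations and $\kappa$ further key bits in which each encryption makes at most one call to a permutation or its inverse. For*
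$$q=2\big(\lceil\kappa/n\rceil+1\big)\big(\lceil\sqrt{8cN}\,\rceil+1\big),$$
*we have $\mathrm{Adv}(q)\ge0.7-1/N-q^2/N^2$.*

When $c$ and $\kappa$ are polynomial in $n$, this attack uses $2^{n/2}\,\mathrm{poly}(n)$ queries. It need not be efficient. It shows that no analysis along the lines of Remark 1 can give a one-call construction more than $n/2+O(\log n)$ bits of security.

## 5 Additive outer layers

### 5.1 Security bound

We now replace the Feistel layers with the masks used in LRW2. Collisions in the transcript graph can then be strongly dependent, since all queries with the same tweak share a mask. We control them through the randomness of the answers.

**Theorem 3.** *Let $k\ge2$, $M_t(x)=x+h(t)$ and $M'_t(y)=y+h'(t)$, where $h,h'$ are independently chosen $k$-wise independent functions. Under Condition 1, construction (1) satisfies*
$$
\mathrm{Adv}(q)\le\Big\{1400\,B\,k^{4k}+2(n+\tau+1)\Big\}\frac qN+2q\Big(\frac{4q}{N}\Big)^{k-1}. \tag{3}
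$$

Suppose that $B$ and $\tau$ are polynomial in $n$. For fixed $k$, the bound tends to zero whenever $q=o(N^{1-1/k})$. For $k=\lceil\sqrt{n/\log_2n}\,\rceil$, it tends to zero whenever $q\le2^{\,n-3\sqrt{n\log_2n}}$.

With the middle layer of Algorithm 1, Lemma 1 gives $B=3$. Hence (3) holds for
$$
\widetilde E_t(x)=\pi_2\!\left(\frac{\gamma}{\pi_1(x+h(t))+g(t)}+g(t)\right)+h'(t),
$$
where $\gamma/0=0$. This construction uses two calls and $O(k)$ field operations. Already for $k=5$, its exponent exceeds $3/4$.

### 5.2 Three-round cascaded LRW2

**Corollary 1.** *Consider three rounds of LRW2 with independent permutations and independent hash functions. Suppose that $h_1,h_3$ are $k$-wise independent and $h_2$ is $\varepsilon$-AXU. Then (3) holds with $B=2+N\varepsilon$.*

The attack of Mennink (2018) on two rounds uses $O(\sqrt n\,2^{3n/4})$ queries regardless of the hash functions. Thus three is the least number of LRW2 rounds for which $(1-o(1))n$ bits of security can be attained.

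## 6 Discussion

We have shown that two fixed-key block cipher calls are necessary and sufficient for an optimally secure tweakable block cipher. Our results concern the number of calls and the security level, and we have not optimized the cost of hashing or the constants. We do not know whether the advantage $O(q/2^n)$ can be reached with two calls and a bounded number of field operations. We also do not know whether three rounds of LRW2 remain nearly optimal when the outer hash functions are only AXU.

---

# Supplement

**Additional notations.** We write $\sqcup$ for the disjoint union of tweak graphs, and set $\rho=q/N$. We use Cayley's formula and the inequality $m^m/m!\le e^{m-1}$ without further mention.

## S1 Proofs

### S1.1 The counting bound

We first record an exact identity, valid for every fixed $L$.

**Lemma S1.** *Let $\Gamma$ be a tweak graph with $|\Gamma|<N$. Adding an isolated vertex does not change $R(\Gamma)$.*

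*Further, let $u$ be a left vertex with no edge labelled $t$, and let $V_t$ be the set of right vertices with no edge labelled $t$. Let $\Gamma^+$ be obtained by joining $u$ to a new right vertex, and $\Gamma+uv$ by joining $u$ to $v\in V_t$, in both cases with label $t$. Then*
$$
R(\Gamma^+)-R(\Gamma)=-\frac1{N-|V|}\sum_{v\in V_t}\big\{R(\Gamma+uv)-R(\Gamma)\big\}. \tag{S1}
$$
*The same holds with left and right exchanged.*

*Proof.* An isolated left vertex multiplies both $Z(\Gamma)$ and $(N)_{|U|}$ by $N-|U|$. The case of a right vertex is the same.

Given an embedding of $\Gamma$, the value $L_t(\varphi(u))$ either lies outside $\psi(V)$ or equals $\psi(v)$ for exactly one $v$. In the second case $v\in V_t$, because an edge $u'v$ labelled $t$ would force $\varphi(u')=\varphi(u)$. Hence
$$Z(\Gamma)=Z(\Gamma^+)+\sum_{v\in V_t}Z(\Gamma+uv).$$
By (2), this reads
$$
(N-q_t)R(\Gamma)=(N-|V|)R(\Gamma^+)+\sum_{v\in V_t}R(\Gamma+uv).
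$$
Since $N-q_t=(N-|V|)+|V_t|$, equation (S1) follows. ∎

*Proof of Theorem 1.* All expectations are conditional on $(M,M')$. Write $W=W_\theta(\Gamma)$ and $p=|\Gamma|$. The empty graph has $R=1$, so assume $p\ge1$. If $W>\theta N/16$, the claimed lower bound is negative. We may thus assume $p\le W\le\theta N/16$, which gives
$$
N-p\ge\frac{15N}{16},\qquad \frac{3W}{N-p}\le\frac\theta5,\qquad \eta:=\frac N{N-p}\le e^{\theta/15}. \tag{S2}
$$

**Step 1: The effect of adding one tree.** Below, $\Gamma_0$ ranges over unions of components of $\Gamma$, including the empty union. Let $R_*=\max_{\Gamma_0}R(\Gamma_0)$, so that $R_*\ge1$. For any tweak graph $T$ that is a tree with $|T|\le p$, not necessarily a part of $\Gamma$, define
$$
d(T\mid\Gamma_0)=R(\Gamma_0\sqcup T)-R(\Gamma_0),\qquad
\delta(T)=\max_{\Gamma_0:\ |\Gamma_0|+|T|\le p}\frac{|d(T\mid\Gamma_0)|}{R_*}.
$$
These quantities are random through $L$. Set
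$$A=\max_T\ e^{-\theta|T|}\,\mathbb E\,\delta(T).$$
This is finite, since there are finitely many trees $T$ up to isomorphism and finitely many values of $L$. By Lemma S1, $\delta(T)=0$ when $|T|=1$.

**Step 2: Removing a leaf.** Let $|T|=m+1\le p$ with $m\ge1$. Remove a leaf of $T$ to obtain $T'$. Suppose that the leaf was joined to the vertex $u$ with label $t$. We take $u$ to be a left vertex, the other case being symmetric.

Fix $\Gamma_0$ with $|\Gamma_0|+m+1\le p$, and put $\Gamma'=\Gamma_0\sqcup T'$. Applying (S1) to $\Gamma'$ gives
$$
|d(T\mid\Gamma_0)|\le|d(T'\mid\Gamma_0)|+\frac1{N-p}\sum_v\big|R(\Gamma'+uv)-R(\Gamma')\big|, \tag{S3}
$$
where $v$ ranges over the right vertices of $\Gamma'$ with no edge labelled $t$. There are two cases.

*Case 1: $v$ lies in a component $S$ of $\Gamma_0$.* Let $T_v$ be the tree obtained by joining $T'$ and $S$ by the edge $uv$. It has $m+s(v)$ vertices and does not otherwise depend on $\Gamma_0$. By the definition of $d$,
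$$
R(\Gamma'+uv)-R(\Gamma')=d(T_v\mid\Gamma_0\setminus S)-d(S\mid\Gamma_0\setminus S)-d(T'\mid\Gamma_0).
$$
All three terms satisfy the size constraint in the definition of $\delta$. The absolute value is therefore at most $R_*\{\delta(T_v)+\delta(S)+\delta(T')\}$. The expression in braces has expectation at most $3Ae^{\theta m}e^{\theta s(v)}$.

*Case 2: $v$ lies in $T'$.* Then $T'+uv$ is connected, with $m$ vertices and $m$ edges. It has one cycle, of even length at most $m$, on which consecutive labels differ. An embedding of a connected graph is determined by the value of a single vertex. The value of a left vertex on the cycle must be a fixed point of the composition read along the cycle. Let $f_v$ be the number of these fixed points. It does not depend on $\Gamma_0$, and $\mathbb Ef_v\le Bm^2$ by Condition 1. We obtain
$$Z(\Gamma'+uv)\le f_vZ(\Gamma_0),\qquad Z(\Gamma')\le NZ(\Gamma_0).$$
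In (2), each added edge multiplies the normalizing factor by at most $N$, and each added vertex divides it by at least $N-p$. Hence $R(\Gamma'+uv)\le f_v\eta^mR_*$ and $R(\Gamma')\le\eta^mR_*$. The corresponding term of (S3) is at most $R_*\eta^m(1+f_v)$.

**Step 3: Contraction.** Divide (S3) by $R_*$ and insert these bounds. Extend the sum from Case 1 to all right vertices $v$ of $\Gamma$ that have no edge labelled $t$ and satisfy $m+s(v)\le p$. The resulting bound does not depend on $\Gamma_0$, so it bounds $\delta(T)$. Taking expectations and using (S2),
$$
\mathbb E\,\delta(T)\le Ae^{\theta m}\Big(1+\frac{3W}{N-p}\Big)+\frac{m\eta^m(1+Bm^2)}{N-p}
\le Ae^{\theta m}e^{\theta/5}+\frac{32B}{15N}\,m^3e^{\theta m/15}.
$$
Multiply by $e^{-\theta(m+1)}$. We have $e^{-4\theta/5}\le1-\theta/2$ on $[0,1]$, and
$$\sup_{m>0}m^3e^{-14\theta m/15}=\Big(\frac{45}{14e\theta}\Big)^3\le\frac{1.7}{\theta^3}.$$
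Maximizing over $T$ gives $A\le(1-\theta/2)A+4B/(\theta^3N)$, and so
$$A\le\frac{8B}{\theta^4N}.$$

**Step 4: Summing over components.** Let $\Delta=\sum_S\delta(S)$, where $S$ ranges over the components of $\Gamma$. Adding components one at a time shows that $|R(\Gamma_0)-1|\le R_*\Delta$ for every $\Gamma_0$. If $\Delta\le1/2$, this gives $R_*\le2$ and then $R(\Gamma)\ge1-2\Delta$. If $\Delta>1/2$, the same inequality holds because $R(\Gamma)\ge0$. Finally, $\mathbb E\Delta\le A\sum_Se^{\theta|S|}\le AW$. ∎

### S1.2 The middle layer and the reduction

*Proof of Lemma 1.* Let $c_i=\beta(t_i)+\beta(t_{i+1})$ for odd $i$, and $c_i=\alpha(t_i)+\alpha(t_{i+1})$ for even $i$. After conjugation by the addition of $\alpha(t_1)$, the composition in Condition 1 is the map $z_0\mapsto z_\ell$ given by
$$
z_i=P(z_{i-1})+c_i\quad(i\text{ odd}),\qquad z_i=P^{-1}(z_{i-1})+c_i\quad(i\text{ even}).
$$
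Some $c_i$ vanishes with probability at most $\ell\varepsilon$, and this event contributes at most $N\varepsilon\ell$ to the expectation. It remains to prove the bound $2\ell^2$ for fixed nonzero $c_1,\dots,c_\ell$.

**Part 1.** We expose the trajectory step by step, as in Broder and Shamir (1987). We may assume $\ell\le\sqrt N\le N/2$, since otherwise the bound is trivial. Fix $z_0$ and sample the table of $P$ lazily. Call a step *fresh* if it creates a new table entry. Step 1 is fresh.

Suppose that steps $1,\dots,i$ are fresh. The value $y$ returned by $P^{\pm1}$ in step $i$ is uniform over $N-i+1$ possibilities, and $z_i=y+c_i\ne y$. The probability that $z_i$ is one of the $i-1$ older values on the same side of the table as $y$ is at most $(i-1)/(N-i+1)$. If this does not happen, the next step is fresh. For $i=\ell$, one of these older values is $z_0$, because $\ell$ is even. Therefore
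$$
\Pr(z_\ell=z_0)\le\sum_{i=1}^\ell\frac{i-1}{N-i+1}\le\frac{\ell^2}N .
$$
Summing over $z_0$ gives the bound $\ell^2$.

**Part 2.** Here $P^{-1}=P$. Each map $z_0\mapsto z_i$ is a bijection, so at most $\ell$ starting values have a zero among $z_0,\dots,z_{\ell-1}$. For all other starting values, $z_\ell$ is the image of $z_0$ under the fractional linear map with matrix
$$
\begin{pmatrix}c_\ell&\gamma\\1&0\end{pmatrix}\cdots\begin{pmatrix}c_1&\gamma\\1&0\end{pmatrix}.
$$
The lower left entry is a polynomial in $\gamma$ of degree at most $\ell$, with constant term $c_1\cdots c_{\ell-1}\ne0$. It vanishes with probability at most $\ell/(N-1)$. When it does not vanish, the fixed points of the fractional linear map are roots of a quadratic, so there are at most two. The expected number of fixed points is thus at most
$$\ell+2+\frac{N\ell}{N-1}\le4\ell\le2\ell^2. \qquad ∎$$

*Proof of Lemma 2.* The advantage is at most the total variation distance between the real and ideal laws of the transcript together with $(M,M')$. Fix $(M,M')$ and a transcript that has positive ideal probability. That probability is $\prod_t1/(N)_{q_t}$.

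Under (1), the same transcript occurs exactly when the restrictions of $\pi_1$ to $U$ and of $\pi_2^{-1}$ to $V$ form an embedding of $\Gamma$. This has probability
$$\frac{\mathbb E[Z(\Gamma)\mid M,M']}{(N)_{|U|}(N)_{|V|}},$$
where $\Gamma$ is held fixed in the expectation. The ratio of the real to the ideal probability is therefore $\mathbb E[R(\Gamma)\mid M,M']$.

The total variation distance is the ideal expectation of the positive part of one minus this ratio. Bound this by one on $G^c$, and by Theorem 1 on $G$. ∎

### S1.3 Optimal security with two calls

*Proof of Lemma 3.* Let $\Omega$ be the set of $(z_1,\dots,z_m)\in\mathbb F^m$ such that $z_i\ne z_j$ whenever $i\ne j$ and $t_i=t_j$. A random stage, applied to coordinate $i$ with tweak $t_i$, defines a Markov kernel on $\Omega$. Every fixed stage permutes $\Omega$, so the uniform law is stationary.

Start from any point of $\Omega$. After the first round, the pairs $(t_i,b_i)$ are distinct except with probability at most $\binom m2 2^{-\lfloor n/2\rfloor}$. Indeed, two inputs with the same tweak and the same half $a$ keep different halves $b$, and otherwise $f_1$ is evaluated at distinct points.

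If these pairs are distinct, the second round makes the $a_i$ independent and uniform. The pairs $(t_i,a_i)$ are then distinct except with at most the same probability. In that case the third round makes the $b_i$ independent and uniform given the $a_i$. So the output of a stage is within total variation distance $k^22^{-\lfloor n/2\rfloor}$ of the uniform law on $\mathbb F^m$.

Any two rows of the kernel are therefore within distance $2k^22^{-\lfloor n/2\rfloor}$, which is at most $2^{-n/4}$ for $n\ge64$. By Dobrushin's contraction inequality, after $4k$ stages the law is within $N^{-k}$ of the uniform law on $\Omega$. Since $|\Omega|\ge(N)_m\ge N^m/2$, every point has probability at most $2N^{-m}+N^{-k}\le3N^{-m}$. ∎

*Proof of Theorem 2.* We may assume $\rho\le2^{-13}$. Lemma 1 with $\alpha=\beta=g$ and $\varepsilon=1/N$ gives Condition 1 with $B=3$. In the ideal experiment, condition on the transcript, so that only $M$ and $M'$ are random.

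Consider $m\le k$ queries and $a$ prescribed equalities between their left endpoints, where the equalities form a forest on the queries. There are $N^{m-a}$ tuples of values that satisfy them. By Lemma 3, they hold with probability at most $3N^{-a}$. The same is true, independently, for right endpoints.

Let $X_m$ be the number of sets of $m$ edges that form a connected subgraph of $\Gamma$. Every such set admits a spanning tree on its $m$ queries in which each link is an equality of left endpoints or of right endpoints. Hence, for $m\le k$,
$$
\mathbb EX_m\le\binom qm m^{m-2}\,2^{m-1}\,\frac{9}{N^{m-1}}\le\frac{9q}{m^2}(2e\rho)^{m-1}. \tag{S4}
$$
Since $k=n+1$ and $2e\rho\le1/2$, we get $\Pr(X_k>0)\le\rho$.

A cycle of even length $m<k$ is a sequence of $m$ queries with $m/2$ disjoint equalities on each side. The probability that such a cycle exists is at most $\sum_{m\ge2}9\rho^m\le\rho$.

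Let $G$ be the event that $X_k=0$ and that there is no cycle of length less than $k$. Then $\Pr(G^c)\le2\rho$. On $G$, the graph $\Gamma$ is a forest whose components have fewer than $k$ edges. A component with $m$ edges contributes $(m+1)e^{m+1}$ to $W_1(\Gamma)$. By (S4),
$$
\mathbb E[W_1(\Gamma)\mathbf 1_G]\le\sum_{m=1}^{k-1}(m+1)e^{m+1}\,\mathbb EX_m\le\frac{18e^2q}{1-2e^2\rho}\le134\,q .
$$
Lemma 2 with $\theta=1$ bounds the advantage by $(2+48\cdot134)\rho\le2^{13}\rho$. ∎

*Proof of Proposition 1.* By adding a dummy call, we may assume that every encryption makes exactly one call. For a fixed $\kappa$-bit key $K$, the call is a function $F_K(t,x)$ with at most $2cN$ values, which specify a permutation, a direction and an input. The ciphertext is a function of $K$, $t$, $x$ and the answer to the call.

Put $j=\lceil\kappa/n\rceil+1$ and $b=\lceil\sqrt{8cN}\,\rceil+1$. The distinguisher makes $q=2jb$ independent uniform encryption queries. It accepts if there is a key $K$ such that $F_K$ takes at most $q-j$ values on the queries, and some assignment of answers to these calls reproduces all the ciphertexts.

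Split the queries into $2j$ batches of size $b$. The probability that independent draws from a common law are distinct is largest for the uniform law. So, for the true key, a batch has no repeated call with probability at most
$$\exp\{-b(b-1)/(4cN)\}\le e^{-2}.$$
By Markov's inequality, at least $j$ batches contain a repeated call with probability at least $1-2e^{-2}>0.7$. On this event, the distinguisher accepts the construction.

For fixed queries, at most $2^\kappa N^{q-j}\le N^{q-1}$ lists of ciphertexts are accepted. The ideal answers can be coupled with independent uniform values $y_i$ so that they agree unless some pair $(t_i,x_i)$ or $(t_i,y_i)$ repeats. Since $\tau\ge n$, such a repetition has probability at most $q^2/N^2$. The ideal acceptance probability is therefore at most $1/N+q^2/N^2$. ∎

### S1.4 Additive outer layers

*Proof of Theorem 3.* Let $D=k^{k-1}$. We may assume $\rho\le1/(128D^4)$, since otherwise the right side of (3) exceeds one.

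We work in the ideal experiment, where the masks $(h,h')$ are independent of the transcript. The *tail* of a query is the vertex corresponding to the submitted value. Its *head* is the vertex corresponding to the answer. Let $\mathcal F_j$ be generated by the first $j$ queries and answers, without the masks. The direction, tweak and input of query $j$ are determined by $\mathcal F_{j-1}$. Given $\mathcal F_{j-1}$ and the masks, each possible answer has probability at most $1/(N-q)\le2/N$.

**Step 1: Degrees.** Let $\mathcal B_1$ be the event that some vertex has degree at least $k$. Edges at a common vertex have distinct tweaks. By $k$-wise independence,
$$
\Pr(\mathcal B_1)\le2\binom qkN^{1-k}\le q\rho^{k-1}.
$$

**Step 2: Chains.** A *chain of length $d$* is a sequence of queries $i_1<\dots<i_d$ in which the head of each is the tail of the next. Let $C_{j,d}$ be the event that a chain of length $d$ ends with query $j$. This event is determined by the masks and $\mathcal F_{j-1}$. Write $\Pr_{\rm m}$ for probability over the masks with the transcript fixed, and set
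$$p_{j,d}=\Pr\nolimits_{\rm m}(C_{j,d}),\qquad \mu_d=\mathbb E\sum_{j=1}^q p_{j,d}.$$
Then $p_{j,d}$ is $\mathcal F_{j-1}$-measurable, and $\mu_1=q$.

Fix $d$. For each of the $2^{n+\tau+1}$ possible queries $\omega$, let $Y_i(\omega)=0$ if $\omega$ has tweak $t_i$, and otherwise let
$$
Y_i(\omega)=N\Pr\nolimits_{\rm m}\big(C_{i,d}\text{ holds and the head of query }i\text{ is the tail of }\omega\big).
$$
This variable is $\mathcal F_i$-measurable, and it lies in $[0,1]$ by pairwise independence. For fixed masks, at most one answer to query $i$ makes its head equal to the tail of $\omega$. Since $C_{i,d}$ does not involve that answer,
$$\mathbb E[Y_i(\omega)\mid\mathcal F_{i-1}]\le2p_{i,d}.$$
Using $e^y\le1+2y$ on $[0,1]$ and conditioning successively, we find
$$
\mathbb E\exp\Big(\sum_{i=1}^q\{Y_i(\omega)-4p_{i,d}\}\Big)\le1 .
$$
Summing over $\omega$ and applying Jensen's inequality gives
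$$\mathbb E\max_\omega\sum_{i=1}^qY_i(\omega)\le4\mu_d+n+\tau+1.$$

Let $\omega_j$ be the $j$th query actually made. Since edges with the same tweak never meet, $p_{j,d+1}\le N^{-1}\sum_{i<j}Y_i(\omega_j)$. Hence
$$\mu_{d+1}\le\rho\,(4\mu_d+n+\tau+1).$$
Let $\mathcal B_2$ be the event that there is a chain of length $k$. As $4\rho\le1/2$, iterating gives
$$
\Pr(\mathcal B_2)\le\mu_k\le q(4\rho)^{k-1}+2(n+\tau+1)\rho .
$$

**Step 3: Components.** We build auxiliary rooted trees, called *clusters*, whose nodes are placed at vertices of $\Gamma$. Process the queries in order.

- If the tail of query $j$ carries no node yet, start a cluster named $j$ with its root at that vertex.
- Whether or not a cluster was started, give the oldest node at the tail a new child, placed at the head of query $j$.

A path of $d$ edges from a root corresponds to a chain of length $d$. The number of children of a node is at most the degree of its vertex. Outside $\mathcal B_1\cup\mathcal B_2$, each cluster thus has at most $\sum_{i=0}^{k-1}(k-1)^i\le D$ nodes.

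The *address* of a node consists of the name of its cluster and its rank in order of creation within the cluster. Say that address $a$ *hits* address $b$ if both exist, $a\ne b$, and $b$ is the oldest node at the vertex of $a$. A root hits nothing, and every other node hits at most one node. The graph $\Gamma$ is obtained from the clusters by identifying $a$ with $b$ whenever $a$ hits $b$.

Fix pairs of addresses $(a_1,b_1),\dots,(a_m,b_m)$ with the $a_i$ distinct. We claim that
$$
\Pr(a_i\text{ hits }b_i\text{ for all }i)\le(2/N)^m. \tag{S5}
$$
To see this, condition on the masks. Before the answer to a query is drawn, the address of the child that it creates is known, and so are the positions of all older nodes. If that address is $a_i$, it hits $b_i$ with conditional probability at most $2/N$. Consider the process that starts at one and, whenever some $a_i$ is created, is multiplied by $N/2$ if $a_i$ hits $b_i$ and by zero otherwise. It is a nonnegative supermartingale, which proves (S5).

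Take $m=2(k-1)$. Let $\mathcal B_3$ be the event that some $m+1$ clusters are joined into a tree by $m$ hits between addresses of rank at most $D$. These hits have distinct sources. Each edge of the tree allows two directions and $D^2$ pairs of ranks. By (S5),
$$
\Pr(\mathcal B_3)\le\binom q{m+1}(m+1)^{m-1}\Big(\frac{4D^2}N\Big)^m\le q\,(4eD^2\rho)^{2(k-1)}\le q\rho^{k-1},
$$
where the last step uses $16e^2D^4\rho\le1$. Outside $\mathcal B_1\cup\mathcal B_2\cup\mathcal B_3$, each component of $\Gamma$ contains at most $m$ clusters. It therefore has at most $mD\le\xi:=2k^k$ vertices.

**Step 4: Cycles.** Let $\mathcal B_4$ be the event that, for some $j$, the graph of the first $j-1$ queries has a component with at most $\xi$ vertices that contains both the tail and the head of query $j$. Conditioning on the masks and on $\mathcal F_{j-1}$, and summing over $j$, gives $\Pr(\mathcal B_4)\le2\xi\rho$.

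**Step 5: Conclusion.** Let $G$ be the event that none of $\mathcal B_1,\dots,\mathcal B_4$ occurs. On $G$, the graph $\Gamma$ is a forest with at most $2q$ vertices, and its components have at most $\xi$ vertices. For $\theta=1/\xi$, we thus have $W_\theta(\Gamma)\le2eq$. By Lemma 2, the advantage is at most
$$
\big\{32eB\xi^4+2\xi+2(n+\tau+1)\big\}\rho+q(4\rho)^{k-1}+2q\rho^{k-1}.
$$
Finally, $32eB\xi^4+2\xi=512eBk^{4k}+4k^k\le1400Bk^{4k}$ and $2\rho^{k-1}\le(4\rho)^{k-1}$. This proves (3). ∎

*Proof of Corollary 1.* Use the representation in Example 2, with $\alpha=h_1+h_2$ and $\beta=h_2+h_3$. The outer layers depend only on $(h_1,h_3)$. Given these, each of the events $\alpha(t)=\alpha(t')$ and $\beta(t)=\beta(t')$ prescribes the value of $h_2(t)+h_2(t')$, and so has probability at most $\varepsilon$. Part 1 of Lemma 1 gives Condition 1 with $B=2+N\varepsilon$, and Theorem 3 applies. ∎
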